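\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand\dd{{\mathrm d}}
\newcommand\BR{\mathbb{R}}
\newcommand\CM{\mathcal{M}}
\newcommand\CH{\mathcal{H}}
\newcommand\CP{\mathcal{P}}
\newcommand\CR{\mathcal{R}}
\newcommand\CS{\mathcal{S}}
\newcommand\Gm{\Gamma}
\newcommand\vep{\varepsilon}
\newcommand\vph{\varphi}
\newcommand\bn{\bar{\nabla}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title[Lipschitz Viscosity Solutions Are Brakke Flows]{Lipschitz Viscosity Solutions of Mean Curvature Flow in Arbitrary Codimension Are Brakke Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A family of Lipschitz graphs of arbitrary codimension that moves by mean curvature in the viscosity sense of Ambrosio and Soner is shown to be a Brakke flow with no loss of mass. If the graphs have dimension $n$, the flow is smooth outside a set of parabolic Hausdorff dimension at most $n-2$, and this bound is attained for every $n\geq4$. The proof rests on a monotone quantity, the integral of a concave function of a density that is obtained from the maximum principle by duality. As an application, Lipschitz viscosity solutions that are area-decreasing are smooth.
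\end{abstract}

\maketitle

\section{Introduction}

The mean curvature flow of $n$-dimensional submanifolds of $\BR^{n+m}$ has two classical weak formulations. Brakke's \cite{Br78} is an inequality for the area measure, and that of Ambrosio and Soner \cite{AS96} is a maximum principle. The following results of \cite{AS96} relate them in one direction.

\begin{thm} \label{thm_AS}
The space-time support of a Brakke flow is a viscosity solution of the mean curvature flow.
\end{thm}

\begin{cor}
A Brakke flow with compact initial support stays inside the level set flow of that support.
\end{cor}

The converse problem is to decide when a viscosity solution is a Brakke flow. For hypersurfaces, Evans and Spruck \cite{ES95} proved that almost every level set of a solution of the level set equation is a Brakke flow; see also Ilmanen \cite{Il94}. For Lipschitz graphs of codimension one, the comparison principle and the estimates of Ecker and Huisken \cite{EH91} even give smoothness. These arguments rely on the fact that hypersurfaces can be ordered. In higher codimension there is no order, and the cone of Lawson and Osserman \cite{LO77} shows that Lipschitz graphs can carry permanent singularities. For time-independent graphs, Savin \cite{Sa18} proved that flat viscosity solutions are smooth, and Dimler \cite{Di23} deduced that Lipschitz ones are smooth almost everywhere. As far as we know, it has remained open whether a Lipschitz viscosity solution of the flow has a generalized mean curvature, and even whether area can be created at its singular set. This article answers these questions in all dimensions and codimensions, with no restriction on the Lipschitz constant.

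We first recall the definition. Denote points of $\BR^{n+m}$ by $X=(x,y)$ and the Euclidean derivative by $\bn$. For a $C^2$ function $\vph(X,t)$ and an $n$-plane $P$, let
\begin{align*}
\Box_P\vph=\partial_t\vph-\tr_P\bn^2\vph ~.
\end{align*}
A relatively closed subset $\CM$ of an open set in $\BR^{n+m}\times\BR$ is a \emph{viscosity solution} if
\begin{align} \label{viscosity}
\text{at every local maximum of } \vph|_{\CM}, \quad \Box_P\vph\geq0 \text{ for some $n$-plane } P ~.
\end{align}
The level set flow of \cite{AS96} has this property. Let $\Omega\subset\BR^n$ be open, let $I$ be an open interval, and let $u:\Omega\times I\to\BR^m$ be continuous, with locally bounded spatial derivative $Du$. Denote the graph of $u(\cdot,t)$ by $\Gm_t$. We call $u$ a \emph{Lipschitz viscosity solution} if $\CM=\{(X,t):X\in\Gm_t\}$ satisfies \eqref{viscosity}. Nothing beyond continuity is assumed in the time variable.

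Here are the main results. Throughout, $n\geq2$ and $m\geq1$; curves are discussed in section \ref{sec_cor}.

\begin{thm} \label{thm_Brakke}
Let $u$ be a Lipschitz viscosity solution. For almost every $t$, the graph $\Gm_t$ has a generalized mean curvature $H$, and $H$ is locally square integrable in space-time. For all $t_1<t_2$ in $I$ and $\vph\in C^\infty_c(\Omega\times\BR^m\times I)$,
\begin{align} \label{Brakke_eq}
\int_{\Gm_{t_2}}\vph-\int_{\Gm_{t_1}}\vph=\int_{t_1}^{t_2}\!\!\int_{\Gm_t}\left(\partial_t\vph+\bn\vph\cdot H-\vph|H|^2\right) ~.
\end{align}
Moreover, $\partial_tu\in L^2_{\mathrm{loc}}$, and $H$ is the normal component of $(0,\partial_tu)$.
\end{thm}

\begin{thm} \label{thm_reg}
A Lipschitz viscosity solution is smooth outside a relatively closed set of parabolic Hausdorff dimension at most $n-2$.
\end{thm}

Space-time $\BR^n\times\BR$ has parabolic dimension $n+2$. The Lawson--Osserman cone shows that Theorem \ref{thm_reg} is sharp when $n\geq4$ and $m\geq3$.

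Recall that the $2$-dilation of $u$ is $\max_{i<j}\lambda_i\lambda_j$, where the $\lambda_i$ are the singular values of $Du$. Area-decreasing maps are those whose $2$-dilation is less than one.

\begin{cor} \label{cor_dil}
A Lipschitz viscosity solution whose $2$-dilation is bounded almost everywhere by a constant less than $\sqrt2$ is smooth.
\end{cor}

Condition \eqref{viscosity} survives uniform limits, so the theorems also apply when no area bound is available.

\begin{cor} \label{cor_lim}
Let $u$ be a locally uniform limit of smooth graphical mean curvature flows $u_k$, with no bound assumed on their gradients or areas. If $Du$ is locally bounded, then the conclusions of Theorems \ref{thm_Brakke} and \ref{thm_reg} hold for $u$.
\end{cor}

Huisken's monotonicity formula \cite{Hu90} cannot be the starting point, since it comes from the inequality that we want to prove. Instead, the Hahn--Banach theorem turns \eqref{viscosity} into a density $\theta\geq0$ on $\CM$ whose mass is conserved across the singular set. We show that the \emph{renormalized area}
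\begin{align} \label{ren_area}
\int_{\Gm_t}\beta(\theta) ~, \qquad \beta \text{ concave and linear near } 0 ~,
\end{align}
is non-increasing in a localized sense. Letting $\beta$ tend to $1$ on $(0,\infty)$ gives Brakke's inequality.

Section \ref{sec_pre} collects elementary consequences of \eqref{viscosity}. Section \ref{sec_density} constructs $\theta$ and studies the points where it is positive. The monotonicity of \eqref{ren_area} and the two theorems are proved in section \ref{sec_main}, and the corollaries in section \ref{sec_cor}. Section \ref{sec_comments} discusses related methods.

\section{Preliminaries} \label{sec_pre}

All assertions are local, so we assume that $u(\cdot,t)$ is $L$-Lipschitz for every $t$. A \emph{solution} will mean a Lipschitz viscosity solution with this bound. We identify $q=(x_q,t_q)$ with the point $(X_q,t_q)$ of $\CM$ above it, and write $Q_r(q)=B_r(x_q)\times(t_q-r^2,t_q+r^2)$. Denote by $\CP^s$ the Hausdorff measure of the parabolic distance $\max\{|x-x'|,|t-t'|^{1/2}\}$.

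At almost every point, $\Gm_t$ has a tangent plane $T$ and the metric $g_{ij}=\delta_{ij}+D_iu\cdot D_ju$. The eigenvalues of $(g^{ij})$ lie in $[(1+L^2)^{-1},1]$. For a function of $(x,t)$ alone, $\Box_T\psi=\partial_t\psi-g^{ij}D_{ij}\psi$. The symbol $\iint$ stands for integration over $\CM$ with respect to $\sqrt{\det g}\,\dd x\,\dd t$.

Solutions are preserved by translations and parabolic dilations. They are also preserved by locally uniform limits, because a local maximum can be made strict by subtracting a small quadratic function, and a strict maximum persists.

\begin{lem} \label{lem_max}
Let $K$ be the part of $\CM$ over a compact cylinder $\bar B\times[t_1,t_0]$ in the domain of a solution, and let $\partial K$ be the part over its parabolic boundary. If $\Box_P\vph\leq0$ on $K$ for all $P$, then $\max_K\vph=\max_{\partial K}\vph$.
\end{lem}

\begin{proof}
Fix $\delta>0$. For small $\sigma>0$ and any $\lambda>0$, the function $\tilde\vph=\vph-\delta t-\lambda(t-t_0)_+^3$ has $\Box_P\tilde\vph<0$ for all $P$ on the part of $\CM$ over $\bar B\times[t_1,t_0+\sigma]$. By \eqref{viscosity}, its maximum there is not interior. If $\lambda$ is large, the maximum is not attained at time $t_0+\sigma$ either. Now let $\sigma\to0$ and $\delta\to0$.
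\end{proof}

\begin{lem} \label{lem_time}
Let $u$ be a solution.
\begin{enumerate}
\item If $s<t$, $R=\sqrt{2n(t-s)}$, and $\bar B_R(x)\times[s,t]$ lies in the domain of $u$, then $|u(x,t)-u(x,s)|\leq(1+L)R$.
\item If $u$ is defined on $\BR^n\times\BR$ and $u(\cdot,0)$ is an affine map $\ell$, then $u(\cdot,t)=\ell$ for all $t\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $X_0=(x,u(x,t))$. The function $\vph(X,\tau)=2n(t-\tau)-|X-X_0|^2$ has $\Box_P\vph=0$ and vanishes at $(X_0,t)$. Apply Lemma \ref{lem_max} on a ball of radius slightly larger than $R$. Since $\vph<0$ on the lateral boundary, $\Gm_s$ has a point within distance $R$ of $X_0$. This gives (1).

In (2), $u-\ell$ is bounded on bounded time intervals by (1). For a unit vector $e\in\BR^m$, apply Lemma \ref{lem_max} on large balls to $e\cdot(y-\ell(x))-\delta(|x|^2+2nt)$, and let $\delta\to0$.
\end{proof}

By Lemma \ref{lem_time} (1), the maps
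\begin{align*}
u_{q,r}(x,t)=r^{-1}\left(u(x_q+rx,t_q+r^2t)-u(q)\right)
\end{align*}
subconverge locally uniformly as $r\to0$. The limits are solutions on $\BR^n\times\BR$, and are called the \emph{blow-ups} of $u$ at $q$.

\begin{lem} \label{lem_cone}
Let $u$ be a time-independent solution on $\BR^n$ whose graph is a cone with vertex $0$. If this cone is invariant under the translations of an $(n-2)$-dimensional subspace, then it is a plane.
\end{lem}

\begin{proof}
By \eqref{viscosity}, a convex function of $X$ whose Hessian has nullity at most $n-1$ has no local maximum on the cone. This property is unaffected by linear changes of coordinates. We may thus assume that the cone is $\{y=w(x_1,x_2)\}$, with $w$ homogeneous of degree one.

Suppose that $s\mapsto w(1,s)$ is not affine. Then some function $e\cdot w(1,s)-a-bs$ vanishes at the ends of an interval and is positive somewhere inside. For small $\delta>0$, the function $e\cdot y-a-bs+\delta(s^2+|y|^2)$ has a local maximum along $y=w(1,s)$, with value $c$, say. By homogeneity,
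\begin{align*}
e\cdot y-(a+c)x_1-bx_2+\delta\,\frac{x_2^2+|y|^2}{x_1}
\end{align*}
has a local maximum on the cone at a point with $x_1=1$. This function is convex on $\{x_1>0\}$, and its Hessian has rank $m+1$, a contradiction. So $w$ is linear on $\{x_1>0\}$. The same holds on every open half-plane, and hence $w$ is linear.
\end{proof}

The next lemma is the parabolic version of a construction of Harvey and Polking \cite{HP70}.

\begin{lem} \label{lem_cut}
Let $K\subset\BR^n\times\BR$ be compact with $\CP^{n+1}(K)=0$, and let $\eta>0$. There is a smooth function $\xi$ with values in $[0,1]$ that vanishes near $K$ and satisfies $\int(1-\xi+|D\xi|)\leq\eta$. If $\CP^n(K)<\infty$, one can arrange in addition that
\begin{align*}
\int\left(|\partial_t\xi|+|D^2\xi|\right)\leq C(n)\,\CP^n(K)+\eta ~.
\end{align*}
\end{lem}

\begin{proof}
Cover $K$ by finitely many distinct parabolic dyadic cubes with sides $r_1\geq r_2\geq\cdots$. Let $\psi_i$ be a standard bump function that equals $1$ near the $i$-th cube and is supported in its double. Put $\xi_i=\prod_{j\leq i}(1-\psi_j)$, and let $\xi$ be the last of these products. Each point lies in the supports of boundedly many $\psi_j$ of each size. Summing geometric series gives $|D\xi_i|\leq Cr_i^{-1}$ and $|\partial_t\xi_i|+|D^2\xi_i|\leq Cr_i^{-2}$. Since $1-\xi=\sum_i\psi_i\xi_{i-1}$, the two integrals are at most $C\sum r_i^{n+1}$ and $C\sum r_i^n$ when $r_1\leq1$. It remains to choose a fine and efficient cover.
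\end{proof}

\section{The Adjoint Density and Its Evolution Equation} \label{sec_density}

\subsection{Adjoint Measures}

Let $U=B\times(t_1,t_0)$ be a cylinder in the domain of a solution $u$; the case $U=\BR^n\times\BR$ is allowed. Let $\Gr$ be the Grassmannian of $n$-planes in $\BR^{n+m}$. An \emph{adjoint measure} on $U$ is a Radon measure $V$ on $\CM|_U\times\Gr$ such that $V(\{t>t'\})>0$ for every $t'<t_0$, and
\begin{align} \label{adjoint}
\int\Box_P\vph\,\dd V=0 \qquad\text{for all }\vph\in C^2_c(B\times\BR^m\times(t_1,t_0)) ~.
\end{align}
Since $u$ is locally bounded, $\vph$ need not have compact support in $y$.

\begin{lem} \label{lem_exist}
An adjoint measure exists on every cylinder whose closure is a compact subset of the domain of $u$.
\end{lem}

\begin{proof}
Let $K$ and $\partial K$ be as in Lemma \ref{lem_max}, and let $q_0\in K$ be the point at time $t_0$ above the center of $B$. On $C(K\times\Gr)\oplus C(\partial K)$, consider the sublinear functional
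\begin{align*}
p(f,h)=(t_0-t_1)\max f_++\max h ~.
\end{align*}
Lemma \ref{lem_max}, applied to $\vph-(t-t_1)\max_{K\times\Gr}(\Box_P\vph)_+$, gives $\vph(q_0)\leq p(\Box_P\vph,\vph|_{\partial K})$. Hence $(\Box_P\vph,\vph|_{\partial K})\mapsto\vph(q_0)$ is a well-defined linear functional dominated by $p$. By the Hahn--Banach theorem, it has an extension dominated by $p$. The extension is non-positive on non-positive pairs. Thus there are finite measures $V,\omega\geq0$ with
\begin{align*}
\vph(q_0)=\int_{K\times\Gr}\Box_P\vph\,\dd V+\int_{\partial K}\vph\,\dd\omega \qquad\text{for all }\vph\in C^2 ~.
\end{align*}
The restriction of $V$ over $U$ satisfies \eqref{adjoint}.

Take $\vph=\sigma\chi((t-t_0)/\sigma)$, where $\chi\in C_c^\infty(\BR)$ and $\chi'(0)=1$. Letting $\sigma\to0$ shows that $V(\{t=t_0\})=0$. Next take $\vph$ supported in $B\times\BR^m\times(t',\infty)$ with $\vph(q_0)=1$. It follows that $V$ has positive mass over $U\cap\{t>t'\}$.
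\end{proof}

Fix an adjoint measure $V$. For $\zeta\in C_c^\infty(B\times\BR^m)$, push $\zeta V$ forward to the time axis. By \eqref{adjoint}, the derivative of this measure is the push-forward of $-(\tr_P\bn^2\zeta)V$. The measure is therefore a function of locally bounded variation. Hence $V=V_t\,\dd t$, where the $V_t$ have locally uniformly bounded mass, and the same identity shows that $t\mapsto\int\zeta\,\dd V_t$ is locally Lipschitz. So the projections of $V_t$ to $\Gm_t$ have a weakly continuous representative $\mu_t$, and
\begin{align} \label{slice}
\frac{\dd}{\dd t}\int\vph\,\dd\mu_t=\int\Box_P\vph\,\dd V_t \qquad\text{for almost every } t ~,
\end{align}
whenever $\vph$ has compact support in space.

Consider the \emph{forward} heat kernel centered at $(Y,s)$, for which
\begin{align*}
G_{Y,s}=\frac{1}{(4\pi(t-s))^{n/2}}\exp\left(-\frac{|X-Y|^2}{4(t-s)}\right) ~,\qquad \Box_PG_{Y,s}=\frac{|(X-Y)^\perp|^2}{4(t-s)^2}\,G_{Y,s} ~.
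\end{align*}
Here $t>s$, and $\perp$ denotes the component orthogonal to $P$. Let $B'\Subset B$, and let $\zeta(x)\geq0$ be a cutoff function that equals $1$ near $\bar B'$. By \eqref{slice},
\begin{align} \label{mono}
\frac{\dd}{\dd t}\int\zeta\,G_{Y,s}\,\dd\mu_t=\int\zeta\,\frac{|(X-Y)^\perp|^2}{4(t-s)^2}\,G_{Y,s}\,\dd V_t+O(1) ~,
\end{align}
uniformly for $Y\in B'\times\BR^m$ and for $s<t$ in a compact subinterval of $(t_1,t_0)$. Thus $\int\zeta\,G_{Y,s}\,\dd\mu_{s+\tau}+C\tau$ is non-decreasing in $\tau$. It is also continuous in $(Y,s)$. It follows that
\begin{align*}
\Theta(q)=\lim_{\tau\downarrow0}\int\zeta\,G_{X_q,t_q}\,\dd\mu_{t_q+\tau}
\end{align*}
exists, and defines a locally bounded, upper semicontinuous function on $U$.

\begin{lem} \label{lem_theta}
There is a locally bounded function $\theta\geq0$ on $U$ such that
\begin{align*}
\int f(X,t,P)\,\dd V=\iint\theta\,f(X,t,T)
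\end{align*}
for every continuous $f$ of compact support. There is no nonempty open set on which $\theta$ vanishes almost everywhere.
\end{lem}

\begin{proof}
Formula \eqref{mono} with center $(Y,t-r^2)$ gives $\mu_t(B_r(Y))\leq Cr^n$, locally uniformly. As $\Gm_t$ is a Lipschitz graph, we can write $V=\vartheta\,\dd x\,\dd t\otimes\nu_{x,t}$, where $\vartheta$ is locally bounded and the $\nu_{x,t}$ are probability measures on $\Gr$.

Identify a plane with the orthogonal projection onto it, and let $M=\vartheta\int P\,\dd\nu$. Almost every $q$ is a Lebesgue point of $M$ with respect to parabolic cylinders, and is such that $u(\cdot,t_q)$ is differentiable at $x_q$. Fix such a point, and let $N$ be the projection onto the normal space there. By Lemma \ref{lem_time} (2), $|N(X-X_q)|=o(r)$ on the part of $\CM$ over $B_r(x_q)\times[t_q,t_q+r^2]$. Take a nonzero $0\leq\zeta\in C_c^\infty(B_1\times(0,1))$, and let
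\begin{align*}
\vph=\zeta\left(\frac{x-x_q}{r},\frac{t-t_q}{r^2}\right)|N(X-X_q)|^2 ~.
\end{align*}
On $\CM$ we have $\Box_P\vph=-2\zeta\tr(PN)+o(1)$. Dividing \eqref{adjoint} by $r^{n+2}$ gives $\tr(M(q)N)=0$ in the limit. Hence $P=T$ almost everywhere with respect to $V$, and we put $\theta=\vartheta/\sqrt{\det g}$.

Suppose that $\theta=0$ almost everywhere near $(x',t')$, and let $(x'',t'')\in U$ with $t''>t'$. Choose a smooth path $\gamma(t)$ in a compact subset of $B$ that equals $x'$ for $t$ near $t'$, with $\gamma(t'')=x''$. For small $\rho>0$, let $h=\rho^2-|x-\gamma(t)|^2$ and $\psi=e^{-at}h_+^3$. Where $h>0$,
\begin{align*}
\Box_T\psi\leq e^{-at}h\left(-ah^2+Ch-\frac{24(\rho^2-h)}{1+L^2}\right)<0 ~,
\end{align*}
provided that $a$ is large. Let $\chi(t)\geq0$ be a cutoff function with $\chi(t'')>0$ that increases only near $t'$. Then \eqref{adjoint} for $\chi\psi$ forces $\theta=0$ almost everywhere near $(x'',t'')$. So $V(\{t>t'\})=0$, contrary to the definition of an adjoint measure.
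\end{proof}

\subsection{The Regular Set}

The plane in \eqref{viscosity} is not required to be tangent to $\Gm_t$, and it might be vertical. Adjoint measures remove this defect.

\begin{lem} \label{lem_tangent}
If $\vph|_\CM$ has a local maximum at $q$, then the essential supremum of $\Box_T\vph$ over any neighborhood of $q$ is non-negative.
\end{lem}

\begin{proof}
Otherwise $\Box_T\vph\leq-c<0$ almost everywhere near $q$, and after a small perturbation the maximum is strict. Take an adjoint measure on a cylinder containing $q$. For $k$ slightly less than $\vph(q)$, the function $(\vph-k)_+^3$, localized near $q$, is admissible in \eqref{adjoint}. But
\begin{align*}
\Box_T(\vph-k)_+^3=3(\vph-k)_+^2\,\Box_T\vph-6(\vph-k)_+|T\bn\vph|^2
\end{align*}
is negative almost everywhere on $\{\vph>k\}$. This contradicts Lemma \ref{lem_theta}.
\end{proof}

Taking $\vph=\pm e\cdot y-\psi(x,t)$, we see that each component $w=e\cdot u$ satisfies
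\begin{align} \label{Pucci}
\mathrm{M}^-(D^2w)\leq\partial_tw\leq\mathrm{M}^+(D^2w)
\end{align}
in the viscosity sense, where $\mathrm M^\pm$ are the Pucci operators with ellipticity constants $(1+L^2)^{-1}$ and $1$. By the Krylov--Safonov estimate (see \cite{WL92}), bounded solutions of \eqref{Pucci} obey interior H\"older bounds. This leads to a parabolic counterpart of Savin's theorem \cite{Sa18} for Lipschitz solutions.

\begin{lem} \label{lem_eps}
There is an $\vep_0=\vep_0(n,m,L)>0$ with the following property. If $u$ is a solution on $Q_1$ and $|u-\ell|\leq\vep_0$ for an affine map $\ell(x)$, then $u$ is a smooth solution of
\begin{align} \label{system}
\partial_tu=g^{ij}D_{ij}u
\end{align}
on $Q_{1/4}$. Its derivatives there are bounded in terms of $n$, $m$, $L$ and their order.
\end{lem}

\begin{proof}
We claim that there is a $\rho\in(0,\frac12)$ such that, for all sufficiently small $\vep$, the bound $|u-\ell|\leq\vep$ on $Q_1$ implies $|u-\ell'|\leq\rho^{3/2}\vep$ on $Q_\rho$ for some affine map $\ell'(x)$.

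Consider solutions with $|u_k-\ell_k|\leq\vep_k\to0$. Since $|D\ell_k|\leq L+1$, we may assume that $D\ell_k\to A$. By \eqref{Pucci}, we may also assume that $v_k=(u_k-\ell_k)/\vep_k$ converges locally uniformly to some $v$. Let $\bar g=\mathrm{Id}+A^{\mathsf T}A$. Suppose that $e\cdot v-\psi$ has a strict local maximum at a point near which $\partial_t\psi-\bar g^{ij}D_{ij}\psi\geq c>0$. If $\delta>0$ is small and $k$ is large, then
\begin{align*}
\vph_k=\frac{e\cdot(y-\ell_k(x))}{\vep_k}-\psi(x,t)+\delta\,\frac{|y-\ell_k(x)|^2}{\vep_k^2}
\end{align*}
has a nearby local maximum on the graph of $u_k$. At that point, \eqref{viscosity} gives a plane $P_k$ with
\begin{align*}
\partial_t\psi-\tr_{P_k}\bn^2\psi+2\delta\vep_k^{-2}\left|(\dd y-\dd\ell_k)|_{P_k}\right|^2\leq0 ~.
\end{align*}
Thus $P_k$ converges to the graph of $A$, and in the limit $c\leq0$, a contradiction. So $v$ solves $\partial_tv=\bar g^{ij}D_{ij}v$ in the viscosity sense, and hence classically. On $Q_\rho$ it differs from an affine map of $x$ by at most $C(n,m,L)\rho^2$. The claim follows by choosing $\rho$ with $C\rho^2\leq\frac12\rho^{3/2}$.

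Iterate the claim at each $q\in Q_{1/2}$. This gives affine maps $\ell_q$ with $|u-\ell_q|\leq Cr^{3/2}$ on $Q_r(q)$, so that $Du$ and $g^{ij}$ are H\"older continuous on $Q_{1/2}$. By Lemma \ref{lem_tangent}, each component of $u$ is a viscosity solution of the linear equation $\partial_tw=g^{ij}D_{ij}w$. It coincides with the classical solution that has the same boundary values, and the Schauder estimates complete the proof.
\end{proof}

Let $\CR$ be the open set on which $u$ is smooth, and let $\CS$ be its complement. Equation \eqref{system}, which is the mean curvature flow of the graph, holds on $\CR$. Lemma \ref{lem_eps} has two consequences that we use repeatedly.
\begin{enumerate}
\item[(R1)] If solutions converge locally uniformly, then they converge smoothly on compact subsets of the regular set of the limit. In particular, a point at which some blow-up is a time-independent linear map is regular.
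\item[(R2)] The set $\CS$ has measure zero. Indeed, if $u(\cdot,t_q)$ is differentiable at $x_q$, then $B_r(x_q)\times(t_q+\frac12r^2,t_q+r^2)\subset\CR$ for small $r$, by Lemma \ref{lem_time} (2) and (R1). So $q$ is not a density point of $\CS$.
\end{enumerate}

On $\CR$, denote by $\frac{\dd}{\dd t}$ the time derivative along the normal motion, and by $\nabla$ and $\Delta$ the intrinsic operators of $\Gm_t$.

\begin{lem} \label{lem_evol}
On $\CR\cap U$, the function $\theta$ is smooth and positive, agrees with $\Theta$, and satisfies
\begin{align} \label{evol_theta}
\left(\frac{\dd}{\dd t}+\Delta\right)\theta=|H|^2\theta ~.
\end{align}
For any smooth function $\beta$ and any $\vph$ that is compactly supported over $\CR\cap U$,
\begin{align} \label{evol_beta}
\iint\beta(\theta)\,\Box_T\vph=\iint\vph\left[-\beta''(\theta)|\nabla\theta|^2+\big(\beta(\theta)-\theta\beta'(\theta)\big)|H|^2\right] ~.
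\end{align}
\end{lem}

\begin{proof}
Along a smooth flow, $\Box_T\vph=(\frac{\dd}{\dd t}-\Delta)\vph$, and the logarithmic derivative of the area element is $-|H|^2$. Therefore \eqref{adjoint} is the weak form of \eqref{evol_theta}. It follows that $\theta$ is smooth, and then that $\theta=\Theta$. If $\theta$ vanished at a regular point, the strong maximum principle would make it vanish nearby at slightly later times, which Lemma \ref{lem_theta} excludes. Finally, \eqref{evol_theta} gives
\begin{align*}
\left(\frac{\dd}{\dd t}+\Delta-|H|^2\right)\beta(\theta)=\beta''(\theta)|\nabla\theta|^2+\big(\theta\beta'(\theta)-\beta(\theta)\big)|H|^2 ~,
\end{align*}
and \eqref{evol_beta} follows by integration by parts.
\end{proof}

\subsection{Points of Positive Density}

\begin{lem} \label{lem_forward}
Let $\Theta(q)>0$, and let $u_\infty=\lim u_{q,r_k}$ be a blow-up.
\begin{enumerate}
\item For $t\geq0$, the graph of $u_\infty(\cdot,t)$ is a cone $\mathbf C$ that does not depend on $t$.
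\item Suppose that $\liminf\Theta(q_k)\geq\Theta(q)$, and that the rescaled points $q_k$ converge to $(Z,\sigma)\in\BR^{n+m}\times\BR$. Then $\mathbf C$ is invariant under the translations along $Z$.
\item If $\mathbf C$ is a plane, then the functions $\theta_k(x,t)=\theta(x_q+r_kx,t_q+r_k^2t)$ converge to $\Theta(q)$ in $L^1_{\mathrm{loc}}(\{t>0\})$.
\end{enumerate}
Moreover, either all the cones $\mathbf C$ that arise at $q$ are planes, or none of them is.
\end{lem}

\begin{proof}
The $\theta_k$ are uniformly bounded. Along a subsequence, the corresponding measures converge to a measure $V^\infty$ on the graph of $u_\infty$ that satisfies \eqref{adjoint}. By \eqref{slice}, the time slices converge for every $t$, and so do their Gaussian integrals. By \eqref{mono} and continuity in the center, a Gaussian integral of $V$ with center near $q$ and small scale is at most $\Theta(q)+o(1)$. Hence
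\begin{align} \label{Gauss_bound}
\int G_{Y,s}\,\dd\mu^\infty_t\leq\Theta(q) \qquad\text{for all } Y \text{ and all } s<t ~.
\end{align}
For $(Z,\sigma)$ as in (2), formula \eqref{mono} also gives the opposite inequality. So equality holds in \eqref{Gauss_bound} for $(Y,s)=(Z,\sigma)$ and all $t>\sigma$. This applies to $(0,0)$, and shows that $V^\infty$ is an adjoint measure on $\BR^n\times\BR$.

Its density $\theta_\infty$ is bounded, so \eqref{mono} holds for $V^\infty$ with no cutoff and no error term. Thus $(X-Z)^\perp=0$ almost everywhere with respect to $V^\infty$ on $\{t>\sigma\}$. By Lemma \ref{lem_evol} and (R2), this holds Lebesgue almost everywhere. Therefore the graph of $u_\infty(\cdot,t)$ is a cone with vertex $Z$ for every $t>\sigma$.

In particular, $u_\infty(\cdot,t)$ is homogeneous for $t\geq0$. For $0\leq s<t$ and $\lambda>0$, Lemma \ref{lem_time} (1) gives
\begin{align*}
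\lambda|u_\infty(x,t)-u_\infty(x,s)|=|u_\infty(\lambda x,t)-u_\infty(\lambda x,s)|\leq C\sqrt{t-s} ~.
\end{align*}
Letting $\lambda\to\infty$ proves (1). A cone with the two vertices $0$ and $Z$ is invariant under the translations along $Z$, which proves (2).

Suppose that $\mathbf C$ is a plane. By \eqref{Gauss_bound}, $\theta_\infty\leq\Theta(q)$. Since equality holds in \eqref{Gauss_bound} at $(0,0)$, we get $\theta_\infty=\Theta(q)$ for $t>0$. By (R1), $\theta_k\to\Theta(q)$ weakly on $\{t>0\}$. On the other hand, $\theta_k\leq\Theta(q)+o(1)$ on compact sets, by the upper semicontinuity of $\Theta$. This proves (3).

The set of blow-ups at $q$ is connected in the topology of locally uniform convergence, being the limit set of a precompact continuous curve. Those for which $\mathbf C$ is a plane form a closed subset. This subset is also open: by Lemma \ref{lem_eps}, a cone $\mathbf C$ close to a plane is smooth at its vertex, and so it is a plane.
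\end{proof}

Call a point with $\Theta(q)>0$ \emph{planar} or \emph{conical} according to the two cases in the last assertion. A planar point need not be regular, because Lemma \ref{lem_forward} says nothing about the past. However, (R1) shows that for each planar $q$ and each $\delta>0$ there is a $\rho>0$ with
\begin{align} \label{paraboloid}
\left\{(x,t):\delta|x-x_q|^2<t-t_q<\rho\right\}\subset\CR ~.
\end{align}

\begin{lem} \label{lem_cover}
The conical points are covered by countably many closed $\CP^n$-null sets. The singular planar points are covered by relatively closed sets $A_1,A_2,\ldots\subset U$ such that
\begin{align} \label{sheet}
|t-t'|\leq|x-x'|^2 \qquad\text{whenever } (x,t),(x',t')\in A_j \text{ and } |t-t'|<1/j ~.
\end{align}
In particular, $\CP^{n+1}(\CS\cap\{\Theta>0\})=0$.
\end{lem}

\begin{proof}
The first part is the dimension reduction argument of Federer and Almgren, as in \cite{Wh97}. At a conical point, the translations that preserve $\mathbf C$ form a subspace of dimension at most $n-3$, by Lemma \ref{lem_cone}. (For $n=2$ there are no conical points.) Fix $\delta\in(0,1)$. By Lemma \ref{lem_forward} (2) and a contradiction argument, each conical point $q$ admits an integer $j$ with the following property. For every $r\leq1/j$ there is an affine subspace $W\subset\BR^n$ of dimension at most $n-3$ such that
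\begin{align*}
Q_r(q)\cap\{\Theta\geq\Theta(q)-1/j\}\subset\{\dist(x,W)\leq\delta r\} ~.
\end{align*}
Let $S_{ij}$ be the set of conical points that admit $j$ and satisfy $i/j\leq\Theta<(i+1)/j$. For $q\in S_{ij}$ and $r\leq1/j$, the set $S_{ij}\cap Q_r(q)$ is covered by $C(n)\delta^{1-n}$ cylinders of radius $\delta r$ centered in $S_{ij}$. Choose $\delta$ with $C(n)\delta\leq\frac12$. After $k$ iterations, the sum of the $n$-th powers of the radii is at most $2^{-k}r^n$. These covers are finite, so the closure of $S_{ij}$ is $\CP^n$-null.

Let $A_j$ be the set of $q\in\CS\cap U$ such that $\{|x-x_q|^2<t-t_q<1/j\}$ contains no point of $\CS\cap U$. This set is relatively closed and satisfies \eqref{sheet}. By \eqref{paraboloid}, the $A_j$ cover the singular planar points. By \eqref{sheet}, $A_j$ is locally a Lipschitz image of a subset of $\BR^n$ with respect to the parabolic distance, so it has locally finite $\CP^n$ measure.
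\end{proof}

\section{Proof of Main Theorems} \label{sec_main}

Fix a cylinder $U$ and an adjoint measure on it, as provided by Lemma \ref{lem_exist}.

\subsection{Monotonicity of the Renormalized Area}

\begin{thm} \label{thm_ren}
Let $\beta:[0,\infty)\to[0,\infty)$ be smooth, concave and non-decreasing, with $\beta(s)=\beta'(0)s$ for $s\leq\vep$, where $\vep>0$. For every non-negative $\vph\in C_c^\infty$ supported over $U$,
\begin{align} \label{ren_ineq}
\iint\beta(\theta)\,\Box_T\vph\geq\iint_\CR\vph\left[-\beta''(\theta)|\nabla\theta|^2+\big(\beta(\theta)-\theta\beta'(\theta)\big)|H|^2\right] ~.
\end{align}
Both terms in the bracket are non-negative.
\end{thm}

\begin{proof}
Denote the left-hand side by $\Lambda(\vph)$. It suffices to show that the distribution $\Lambda$ is non-negative. For then it is a measure, and \eqref{evol_beta} identifies its restriction over $\CR$.

Let $F\subset U$ be the complement of the largest open set over which $\Lambda\geq0$. By \eqref{evol_beta}, $F$ misses $\CR$. It also misses the open set $\{\Theta<\vep\}$. Indeed, $\beta(\theta)=\beta'(0)\theta$ almost everywhere on that set, and $\Lambda$ vanishes over it by \eqref{adjoint}. Thus
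\begin{align*}
F\subset\CS\cap\{\Theta\geq\vep\} ~.
\end{align*}
Suppose that $F\neq\emptyset$. By Lemma \ref{lem_cover} and Baire's theorem, there is an open set $U'\Subset U$ such that $F'=F\cap U'$ is nonempty, and is either $\CP^n$-null or contained in one $A_j$. In the second case, shrink $U'$ so that its extent in time is less than $1/j$. In both cases $\CP^n(F')<\infty$. We reach a contradiction by proving that $\Lambda(\vph)\geq0$ for every $\vph\geq0$ supported over $U'$.

Let $F_\vph$ be the part of $F'$ that lies under the support of $\vph$, and apply Lemma \ref{lem_cut} to it. We have $\Lambda(\xi\vph)\geq0$, and the coefficients of $\Lambda$ are bounded over $U'$. Estimating $\Lambda((1-\xi)\vph)$ and letting $\eta\to0$, we find
\begin{align} \label{crude}
\Lambda(\vph)\geq-C\,\CP^n(F_\vph)\,\sup\vph ~,
\end{align}
with $C$ independent of $\vph$. This settles the first case.

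In the second case, we remove most of $F'$ with cutoff functions that are thin in time. By Lemma \ref{lem_cover}, $\CP^n$-almost every $q\in F'$ is planar. Fix $\delta\in(0,1)$. At a planar point, as $r\to0$,
\begin{align} \label{uniform}
\sup_{Q_{3r}(q)}\Theta\leq\Theta(q)+o(1) ~,\qquad \int_{t_q+\delta r^2}^{t_q+2\delta r^2}\!\!\int_{B_{3r}(x_q)}|\theta-\Theta(q)|\,\dd x\,\dd t=o(r^{n+2}) ~.
\end{align}
The first relation is upper semicontinuity, and the second is Lemma \ref{lem_forward} (3). Let $r$ run through the negative powers of $2$. By Egorov's theorem, there is a set $E\subset F'$ of planar points with $\CP^n(F'\setminus E)<\delta$ on which \eqref{uniform} is uniform, and on which \eqref{paraboloid} holds with $\delta/10$ in place of $\delta$ and with a common $\rho$. Suppose that $9r^2<\rho$, and let $q,q'\in E$ satisfy $|x_q-x_{q'}|\leq3r$. Then $|t_q-t_{q'}|<\rho$ by \eqref{sheet}. Since both points are singular, \eqref{paraboloid} gives
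\begin{align} \label{thin}
|t_q-t_{q'}|<\delta r^2 ~.
\end{align}

Choose points $q_i=(x_i,t_i)\in E$ such that $\{x_i\}$ is a maximal $r$-separated subset of the projection of $E$ to $\BR^n$. There are at most $Cr^{-n}$ of them, with $C$ independent of $\delta$. Choose $0\leq\eta_i\in C_c^\infty(B_{3r}(x_i))$ with $r|D\eta_i|+r^2|D^2\eta_i|\leq C$, such that $\sum\eta_i\leq1$ with equality on $\bigcup B_{2r}(x_i)$. Let $\chi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$ and be monotone on either side of $0$. Put
\begin{align*}
\chi_i(t)=\chi\left(\frac{t-t_i}{\delta r^2}\right) ~,\qquad \psi=\sum_i\eta_i\chi_i ~.
\end{align*}
Then $0\leq\psi\leq1$, and $\psi=1$ near each point of $E$ by \eqref{thin}. From now on, $C$ may depend on $\vph$, but not on $\delta$ or $r$. By \eqref{crude},
\begin{align} \label{outside}
\Lambda((1-\psi)\vph)\geq-C\delta ~.
\end{align}

To estimate $\Lambda(\eta_i\chi_i\vph)$, note that \eqref{adjoint} allows us to subtract any multiple of $\theta$ from $\beta(\theta)$. With $\Theta_i=\Theta(q_i)$, let
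\begin{align*}
\omega_i=\beta(\theta)-\frac{\beta(\Theta_i)}{\Theta_i}\,\theta ~.
\end{align*}
Since $\beta$ is Lipschitz, $|\omega_i|\leq C|\theta-\Theta_i|$. By concavity, $\omega_i\geq0$ where $\theta\leq\Theta_i$. Hence $\omega_i\geq-o(1)$ almost everywhere on $Q_{3r}(q_i)$, by the first part of \eqref{uniform}. The support of $\eta_i\chi_i$ has measure at most $C\delta r^{n+2}$, and on it
\begin{align*}
\Box_T(\eta_i\chi_i\vph)=\vph\,\eta_i\chi_i'+O(r^{-2}) ~.
\end{align*}
Therefore
\begin{align*}
\Lambda(\eta_i\chi_i\vph)=\iint\omega_i\,\Box_T(\eta_i\chi_i\vph)\geq\iint\omega_i\,\vph\,\eta_i\chi_i'-C\delta r^n ~.
\end{align*}
For $t<t_i$, the function $\chi_i'$ is non-negative and has integral one. This part of the last integral is thus at least $-o(r^n)$. For $t>t_i$, $\chi_i'$ is supported in $[t_i+\delta r^2,t_i+2\delta r^2]$ and bounded by $C/(\delta r^2)$. This part is $o(r^n)$, by the second part of \eqref{uniform}. Summing over $i$ gives $\Lambda(\psi\vph)\geq-C\delta-o(1)$. Add \eqref{outside}, let $r\to0$, and then let $\delta\to0$. We conclude that $\Lambda(\vph)\geq0$.
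\end{proof}

\subsection{Proof of Theorem \ref{thm_reg}}

\subsubsection*{The First Variation}

Fix a smooth function $\beta$ with $\beta(s)=s$ on $[0,\frac12]$, $\beta''<0$ on $(\frac12,2)$, and $\beta=1$ on $[2,\infty)$. Apply Theorem \ref{thm_ren} to $\beta_k(s)=\beta(ks)$. The left-hand side of \eqref{ren_ineq} is bounded independently of $k$. Since $\theta>0$ on $\CR$ and $\CS$ is null, Fatou's lemma gives
\begin{align} \label{pre_Brakke}
\iint\vph|H|^2\leq\iint\Box_T\vph \qquad\text{for }\vph\geq0 ~.
\end{align}
Here $H$ is the classical mean curvature, defined on $\CR$. In particular, $H\in L^2_{\mathrm{loc}}$.

Let $\gamma$ be a smooth non-decreasing function that vanishes on $[0,1]$ and equals $1$ on $[\frac32,\infty)$, and let $\gamma_k=\gamma(k\Theta)$. On $\CR$ we have $|\nabla\gamma_k|^2\leq-C\beta_k''(\theta)|\nabla\theta|^2$. By \eqref{ren_ineq}, $\nabla\gamma_k$ is bounded in $L^2(\CR\cap U')$ for every $U'\Subset U$. It is supported in $\{\theta\leq2/k\}$, whose measure in $U'$ tends to zero. Hence $\nabla\gamma_k\to0$ in $L^1(\CR\cap U')$.

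Let $Y$ be a smooth vector field that is compactly supported over $U'$. The compact set $\CS\cap\{\Theta\geq1/k\}\cap\bar U'$ is $\CP^{n+1}$-null by Lemma \ref{lem_cover}. Let $\xi$ be a cutoff function for it from Lemma \ref{lem_cut}. Then $\xi\gamma_kY$ is smooth and compactly supported over $\CR$, so
\begin{align*}
\iint\xi\gamma_k\left(\operatorname{div}_TY+H\cdot Y\right)=-\iint_\CR Y\cdot\left(\xi\nabla\gamma_k+\gamma_k\nabla\xi\right) ~.
\end{align*}
Let $\eta\to0$ in Lemma \ref{lem_cut}, and then let $k\to\infty$. We obtain $\iint(\operatorname{div}_TY+H\cdot Y)=0$. Thus $H$ is the generalized mean curvature of $\Gm_t$ for almost every $t$. With $Y=\bn\vph$, inequality \eqref{pre_Brakke} becomes
\begin{align} \label{Brakke_ineq}
\iint\left(\partial_t\vph+\bn\vph\cdot H-\vph|H|^2\right)\geq0 \qquad\text{for }\vph\geq0 ~.
\end{align}
Consequently, the area measures of the $\Gm_t$ have essential limits from the left at every time. These limits form an integral Brakke flow, which agrees with the area measure of $\Gm_t$ for almost every $t$.

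\subsubsection*{Tangent Flows}

We use two known results.
\begin{enumerate}
\item[(a)] (Huisken \cite{Hu90}, White \cite{Wh97}.) At each point of an integral Brakke flow, tangent flows exist and are self-similar for $t<0$, with $H=-\frac12X^\perp$ at $t=-1$. Outside a set of parabolic Hausdorff dimension at most $n-2$, every point has a tangent flow that, for $t<0$, is either invariant under $n-1$ independent spatial directions of translation, or is a static cone invariant under at least $n-3$ such directions.
\item[(b)] (Barbosa \cite{Ba79}, Fischer-Colbrie \cite{FC80}; see \cite{Di23}.) A stationary Lipschitz graph of dimension $n$ is smooth if $n\leq3$. For $n\geq4$, its singular set has dimension at most $n-4$.
\end{enumerate}
Consider a tangent flow at $q$ of one of the two kinds in (a). Passing to a subsequence, we may assume that the same rescalings of $u$ converge to a blow-up $u_\infty$. By (R1) and (R2), the gradients converge almost everywhere. So the tangent flow is the area measure of the graph of $u_\infty(\cdot,t)$ for almost every $t$. For $t<0$, this graph is therefore $\sqrt{-t}\,\Sigma$, where $\Sigma$ is an entire Lipschitz graph with $H=-\frac12X^\perp$. We claim that $\Sigma$ is a plane.

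If $\Sigma$ is a static cone that is not a plane, then it is singular along a subspace of dimension at least $n-3$. This contradicts (b).

Otherwise $\Sigma$ is the orthogonal product of $\BR^{n-1}$ with a properly embedded, unbounded Lipschitz curve. In the arclength parameter, this curve solves $X''=-\frac12X^\perp$ weakly, and is thus smooth. Then
\begin{align*}
\left(|X^\perp|^2\right)'=\left(|X|^2-(X\cdot X')^2\right)'=(X\cdot X')\,|X^\perp|^2 ~,
\end{align*}
so $|X^\perp|^2e^{-|X|^2/2}$ is constant. As the curve is unbounded, the constant is zero, and the curve is a line through the origin. This proves the claim.

So $u_\infty$ is a fixed linear map for $t\leq0$, and also for $t\geq0$ by Lemma \ref{lem_time} (2). By (R1), $q$ is regular. Theorem \ref{thm_reg} now follows from (a). \qed

\subsection{Proof of Theorem \ref{thm_Brakke}}

We have already shown that $H$ is the generalized mean curvature and lies in $L^2_{\mathrm{loc}}$. By Theorem \ref{thm_reg}, $\CP^n(\CS)=0$. Lemma \ref{lem_cut} gives functions $\xi_k\to1$ that vanish near any given compact part of $\CS$, and such that $\partial_t\xi_k$, $D\xi_k$ and $D^2\xi_k$ tend to $0$ in $L^1$. Since the flow is smooth on $\CR$,
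\begin{align*}
\iint\Box_T(\xi_k\vph)=\iint\xi_k\vph|H|^2 ~.
\end{align*}
In the limit, equality holds in \eqref{pre_Brakke} and \eqref{Brakke_ineq} for every $\vph$. Each time slice of $\CS$ is Lebesgue null, and $Du$ is bounded, and continuous on $\CR$. So $\int_{\Gm_t}\vph$ is continuous in $t$, and \eqref{Brakke_eq} follows.

On $\CR$, the normal component of $(0,\partial_tu)$ is $H$, and hence $|\partial_tu|\leq\sqrt{1+L^2}\,|H|$. Since $u\,\partial_t\xi_k\to0$ in $L^1_{\mathrm{loc}}$, the classical derivative on $\CR$ is the weak time derivative of $u$. \qed

\section{Implications and Examples} \label{sec_cor}

\subsection{Maps of Bounded $2$-Dilation}

\begin{proof}[Proof of Corollary \ref{cor_dil}]
Suppose that the $2$-dilation is at most $\kappa<\sqrt2$, and let $f=\log\sqrt{\det g}$. Let $A=(h_{\alpha ij})$ be the second fundamental form in a frame adapted to the singular value decomposition of $Du$. Along a smooth flow, Wang's formula \cite{W02} reads
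\begin{align*}
\left(\Delta-\frac{\dd}{\dd t}\right)f=|A|^2+\sum_{i,k}\lambda_i^2h_{(n+i)ik}^2+2\sum_{k}\sum_{i<j}\lambda_i\lambda_j\,h_{(n+i)jk}\,h_{(n+j)ik} ~.
\end{align*}
As observed by Ding, Jost and Xin \cite{DJX24}, the right-hand side is at least $c|A|^2$, where $c=1-\kappa/\sqrt2$. Indeed, the cross terms with $k\in\{i,j\}$ are controlled by $2|ab|\leq(a^2+2b^2)/\sqrt2$. Among the three cross terms that belong to a triple of distinct indices, at least one is non-negative. The other two are controlled by $2|b|(|a|+|a'|)\leq\sqrt2(a^2+a'^2+b^2)$.

Take any tangent flow at a point $q$. As in the proof of Theorem \ref{thm_reg}, it comes from a blow-up $u_\infty$ whose graph is $\sqrt{-t}\,\Sigma$ for $t<0$. By (R1) and (R2), $u_\infty$ also has $2$-dilation at most $\kappa$. Its singular set is $\CP^n$-null, so almost every time slice of this set is $\CH^{n-2}$-null. By self-similarity, the singular set of $\Sigma$ is $\CH^{n-2}$-null. On the regular part of $\Sigma$,
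\begin{align*}
\Delta f-\tfrac12X\cdot\nabla f\geq c|A|^2 \qquad\text{and}\qquad |\nabla f|\leq C|A| ~.
\end{align*}
For $\zeta$ compactly supported in the regular part, integration by parts gives
\begin{align*}
\int_\Sigma\zeta^2|A|^2e^{-|X|^2/4}\leq C\int_\Sigma|\nabla\zeta|^2e^{-|X|^2/4} ~.
\end{align*}
A closed $\CH^{n-2}$-null set has zero capacity, so the right-hand side can be made to tend to $0$ while $\zeta\to1$. Hence $A=0$ on the regular part, which is connected and dense. Thus $\Sigma$ is a plane, and $q$ is regular by Lemma \ref{lem_time} (2) and (R1).
\end{proof}

\subsection{Limits of Smooth Flows}

\begin{proof}[Proof of Corollary \ref{cor_lim}]
On a smooth flow, $\Box_T\vph=(\frac{\dd}{\dd t}-\Delta)\vph\geq0$ at any local maximum. So each $u_k$ satisfies \eqref{viscosity}. The stability of \eqref{viscosity} under locally uniform convergence uses no gradient bound. Hence $u$ is a Lipschitz viscosity solution.
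\end{proof}

\subsection{Curves}

If $\CM$ satisfies \eqref{viscosity} with $n=1$, then its product with a line satisfies \eqref{viscosity} with $n=2$: add the direction of the line to $P$. The singular set of the product is invariant along the line, and has dimension at most zero by Theorem \ref{thm_reg}. So it is empty, and Lipschitz viscosity solutions of the curve shortening flow are smooth in every codimension.

\subsection{The Lawson--Osserman Cone}

Let $h:S^3\to S^2$ be the Hopf map. By \cite{LO77}, the graph of
\begin{align*}
u(x)=\frac{\sqrt5}{2}\,|x|\,h\left(\frac{x}{|x|}\right) ~,\qquad x\in\BR^4 ~,
\end{align*}
is a singular stationary cone. Its product with $\BR^{n-4}$ is a static Brakke flow, and hence a Lipschitz viscosity solution by Theorem \ref{thm_AS}. The singular set $\BR^{n-4}\times I$ has parabolic dimension $n-2$. So the bound in Theorem \ref{thm_reg} cannot be lowered for $n\geq4$ and $m\geq3$.

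\section{Comments on related methods and earlier results} \label{sec_comments}

Time-independent sets that satisfy \eqref{viscosity} are the $(n,0)$ sets of White \cite{Wh16}, who showed that they arise as area blow-up sets of minimal varieties. De Philippis, Gasparetto and Schulze \cite{DGS24} used viscosity techniques to reprove the regularity theorems of Allard and Brakke. In their work the varifold structure is a hypothesis, whereas here it is the conclusion.

Several ingredients of the proof have precedents. The duality in Lemma \ref{lem_exist} is of the kind used by Harvey and Lawson \cite{HL09} to construct Jensen measures and Green currents in calibrated geometry. An adjoint measure may be thought of as the occupation measure of the controlled diffusion in the representation formula of Soner and Touzi \cite{ST03}. Adjoint solutions of equations in non-divergence form were studied by Bauman \cite{Bau84} and by Fabes and Stroock \cite{FS84}. For smooth minimal submanifolds, the comparison with the forward heat kernel goes back to Cheng, Li and Yau \cite{CLY84}. Composing a density with a nonlinear function $\beta$ is the renormalization of DiPerna and Lions \cite{DL89}.

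Finally, we point out why the renormalization is needed. Before Theorem \ref{thm_ren}, nothing is known about the size of the potential $|H|^2$ in \eqref{evol_theta}. So there is no Harnack inequality for $\theta$, and $\theta$ may vanish on a large part of the singular set. The linearity of $\beta$ near $0$ disposes of that part. Where $\Theta>0$, formula \eqref{mono} controls only the future of a point, and leaves room for singular sheets of positive $\CP^n$ measure. The concavity of $\beta$ gives the contribution of these sheets a favorable sign.

\end{document}
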